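\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\g}{\mathfrak g}
\newcommand{\slt}{\mathfrak{sl}(2)}
\newcommand{\cA}{\mathscr A}
\newcommand{\cE}{\mathscr E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cat}{\mathscr C}
\newcommand{\oo}{\mathfrak o}
\newcommand{\f}{\mathsf f}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\op}{\mathrm{op}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
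\newtheorem{cor}[theo]{Corollary}

\begin{document}
\title[Holonomy bundles, Frobenius and the Verlinde formula]
{Holonomy bundles, the Frobenius morphism and the Verlinde formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum group at a root of unity attaches a projective space to a flat
$G$-connection on a punctured surface. These spaces form a bundle over the
character variety, on which the holonomy representations of braid groups
and mapping class groups act. We determine all the rational characteristic
classes of this bundle, for every simple group $G$, every root of unity of
large prime order $p$, and very general monodromy at the punctures. The
proof shows that its algebra of endomorphisms is a lift to characteristic
zero of the direct image of the structure sheaf under Frobenius. As a
consequence, inserting the bundle in the Riemann--Roch integral of
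Chern--Simons theory multiplies the level by $p$. We also show that the
trace of a mapping class at a nondegenerate fixed point is nonzero for
large $p$. Finally we prove the conjecture of Geer and Patureau-Mirand that
the semi-cyclic invariants of links are the Akutsu--Deguchi--Ohtsuki
invariants.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
At a root of unity, the non-restricted quantum group of a simple group $G$
has families of modules parametrized by elements of $G$. Kashaev and
Reshetikhin \cite{KR} used them to define invariants of tangles whose
complement carries a flat $G$-connection. For $\slt$, Geer and
Patureau-Mirand \cite{GP} renormalized this construction in the case of
reducible connections, and the general case was treated in \cite{BGPR}.
These works belong to a program whose goal is a quantum field theory for
$3$-manifolds with flat connections; see \cite{CDGG,Kin,CGHP,Neg}.

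The computations of \cite{GP} suggested that their invariants do not see
the non-abelian part of the connection. So it is natural to ask how the
theory depends on the connection at all. On a surface the question has a
precise form. The state space of a flat connection is defined up to
scalars, and so one has a bundle of projective spaces over the character
variety. We call it the \emph{holonomy bundle}.

The existence of such bundles is the subject of the Azumaya theorems. These
were proved for $\slt$ by Frohman, Kania-Bartoszynska and L\^e
\cite{FKL,FKL2}, following Bonahon and Wong \cite{BW}, and for closed
surfaces and general $G$ by Ganev, Jordan and Safronov \cite{GJS}. The same
bundles occur in physics \cite{CDGG,GMNY}. The Azumaya theorems describe
the fibers. To our knowledge, the characteristic classes had not been
computed, even for $\slt$.

We compute them here. Let $\Sigma$ be a surface with $n\ge1$ punctures and
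negative Euler characteristic, and let $T\subset G$ be a maximal torus. For
$t\in T^n$ let $X_t$ be the variety of irreducible flat connections on
$\Sigma$, with only central automorphisms, whose monodromies at the
punctures are conjugate to $t_1,\dots,t_n$. For very general $t$ it is a
symplectic variety of some dimension $2d$, and we write
$\pm x_1,\dots,\pm x_d$ for the Chern roots of its tangent bundle. A
primitive $p$-th root of unity $\xi$ and a $p$-th root $s$ of $t$ determine
a sheaf of algebras $\cA_s$ on $X_t$. If an Azumaya algebra $\cA$ is
written locally as $\End(V)$, the class
$$\kappa(\cA)=\ch(V)\,e^{-c_1(V)/\rk V}$$
is globally defined. Its components generate all the rational
characteristic classes of the projective bundle $\mathbb P(V)$.

\begin{theo}\label{T:main}
Let $G$ be simple and simply connected. There is a number $p_0$, depending
only on $G$ and $\Sigma$, such that the following hold for every prime
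$p>p_0$, every very general $t$, and all choices of $\xi$ and $s$.
\begin{enumerate}
\item The sheaf $\cA_s$ is an Azumaya algebra of degree $p^d$.
\item It has a locally free model over a discrete valuation ring whose
reduction in characteristic $p$ is $F_*\cO$, where $F$ is the relative
Frobenius morphism of the character variety.
\item In $H^*(X_t,\Q)$ one has
$$\kappa(\cA_s)=\prod_{i=1}^d\frac{\sinh(x_i/2)}{\sinh(x_i/2p)}.$$
\end{enumerate}
\end{theo}

This relates the holonomy theory to ordinary Chern--Simons theory. Let
$G=SL_N$, let $t$ be unitary, and let $M\subset X_t$ be the compact moduli
space of flat $SU(N)$-connections. We will deduce that for every
$\eta\in H^2(M,\mathbb R)$,
\begin{equation}\label{E:level}
\int_M e^{\eta}\,\kappa(\cA_s)\,\widehat A(M)=\int_M e^{p\eta}\,\widehat A(M).
\end{equation}
Thus the Riemann--Roch integral at the fractional level $(k+N)/p$, with
coefficients in the holonomy bundle, is the Verlinde number of level $k$.
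The formula in (3) also shows that in general the holonomy bundle is
topologically nontrivial and has no projectively flat connection.

The same method applies to the traces of mapping classes, which for $\slt$
are the subject of \cite{BWY}. At a nondegenerate irreducible fixed point
$\rho$ of a mapping class $\vp$, they satisfy a congruence with
$\det(1-d_\rho\vp)$ and so do not vanish (Theorem \ref{T:trace}). At
reducible connections, on the other hand, the observation of \cite{GP} is
correct: we prove their conjecture for all links and all roots of unity
(Theorem \ref{T:semi}).

These results fall short of a full description of the theory. The bound
$p_0$ is not effective, and Theorem \ref{T:main} does not cover roots of
unity of composite order. Equation \eqref{E:level} is an equality of
numbers; we do not construct an isomorphism of state spaces. We prove
nothing about the volume conjectures for these invariants.

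Section \ref{S:outline} sketches the argument. Section \ref{S:algebras}
introduces the algebras and proves three propositions about them. The
reduction modulo $p$ is carried out in Section \ref{S:frob}, and the
characteristic classes are computed in Section \ref{S:chern}. Section
\ref{S:example} treats the semi-cyclic modules.

\subsection{Acknowledgments}
The principle that quantum Frobenius lifts ordinary Frobenius is Lusztig's
\cite{Lu90}. The use of the Poisson orders of Brown and Gordon \cite{BG} to
spread the Azumaya property along a symplectic leaf is taken from
\cite{GJS,FKL2}, and part (1) of Theorem \ref{T:main} is a variant of their
results. The computation of the class of $F_*\cO$ is that of Pink and
R\"ossler \cite{PR}. The proof of Theorem \ref{T:semi} is close in spirit
to the gauge invariance established in \cite{BGPR}.

\section{Outline of the argument}\label{S:outline}

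The quantum moduli algebra $A$ of $\Sigma$ depends on a parameter $v$. At
$v=1$ it is the ring $Z$ of functions on the character variety. At $v=\xi$
it contains a central copy of $Z$, given by quantum Frobenius.

Modulo $1-\xi$ the two specializations coincide. So the algebra at $v=\xi$
becomes commutative, and its central copy of $Z$ becomes the subring of
$p$-th powers. This identifies the reduction of $\cA_s$ with $F_*\cO$. A
fiber of $F_*\cO$ is a truncated polynomial ring with a nondegenerate
Poisson bracket. Such a ring has no proper nonzero Poisson ideal, which
forces its lift to be a central simple algebra.

For large $p$ the \'etale cohomology of the character variety is unchanged
by reduction modulo $p$. Hence $\ch(\cA_s)=\ch(F_*\cO)$, and this class can
be computed from the tangent bundle. It is the product of $\kappa(\cA_s)$
and $\kappa(\cA_s^{\op})$. The two factors are exchanged by the Galois
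symmetry $\xi\mapsto\xi^{-1}$, which we show acts trivially on them. So
each is the square root of $\ch(F_*\cO)$.

\section{Character varieties and quantum moduli algebras}\label{S:algebras}

\subsection{Character varieties}
We regard $G$ as a split group scheme over $\Z$, with maximal torus $T$,
weight lattice $P$ and Weyl group $W$. Let $\Sigma$ be oriented of genus
$g$, and let $\gamma_1,\dots,\gamma_n$ be loops around the punctures. The
fundamental group is free of rank $m=2g+n-1\ge2$. Put
$$Z=\Z[G^m]^G,\qquad X=\Spec Z,\qquad B=(T/W)^n.$$
The values of the fundamental characters on the $\gamma_i$ define a
morphism $b:X\to B$ to an affine space.

Let $X^\circ\subset X_\Q$ be the smooth open set of representations with
closed orbit whose centralizer is the center of $G$. We say that
$t\in T(\C)^n$ is \emph{very general} if its $n\rk G$ coordinates are
algebraically independent over $\Q$. For such $t$ let $X_t$ be the fiber of
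$X^\circ$ over the image of $t$ in $B$. It is defined over $\Q(t)$ and is
smooth of dimension
$$2d=(2g-2)\dim G+n(\dim G-\rk G).$$
The Goldman bracket on $X$ restricts to a nondegenerate bracket on $X_t$
\cite{GHJW}.

\subsection{The quantum moduli algebra}\label{SS:facts}
Normalize the invariant form so that short roots have square length $2$,
and choose $D\ge1$ with $D(P,P)\subset\Z$. Put $\Lambda=\Z[v^{\pm1}]$ and
$q=v^D$. Let $U$ be the quantum group with divided powers over $\Lambda$;
all its modules will be integrable and $P$-graded. Let $O$ be the quantum
coordinate Hopf algebra over $\Lambda$ \cite[Ch.~29]{Lu}, with counit $e$.
The $R$-matrix defines a bilinear form $\mathsf r$ on $O$.

The graph algebra $L$ of \cite{AGS,BR} is an algebra in the category of
$U$-modules, with underlying module $O^{\otimes m}$; see also
\cite{BBJ,BFR}. To define it, one presents $\Sigma$ as a disc with $m$
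bands and places a matrix coefficient on each band. The product is given by
stacking, the crossings being evaluated with the $R$-matrix. In formulas,
\begin{equation}\label{E:product}
a\cdot a'=\sigma(a_{(1)},a'_{(1)})\,a_{(0)}a'_{(0)}.
\end{equation}
Here $a\mapsto a_{(0)}\otimes a_{(1)}$ is the coaction given by the left
and right coproducts on the $m$ factors. The form $\sigma$ is a convolution
product of copies of $\mathsf r$, composed with flips and antipodes.

For a commutative $\Lambda$-algebra $S$ put $A_S=(L\otimes S)^U$. We write
$A_\xi$ when $S=\C$ and $v=\xi$. From now on $p$ is a prime not dividing
$6D$, and $\xi$ is a primitive $p$-th root of unity. We use the following
standard facts.

\begin{enumerate}
\item[(A1)] \emph{Classical limit} \cite{AGS,FR}. At $v=1$ one has
$L=\Z[G^m]$. The bracket $(aa'-a'a)/(v-1)$ is the Fock--Rosly bracket
attached to the derivative of $\mathsf r$ at $v=1$, which is a tensor in
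$\g\otimes\g$ with nonzero invariant symmetric part. On invariant functions
the Fock--Rosly expression depends only on the symmetric part of the
tensor. When this part is invariant and nonzero, it is a nonzero multiple
of the Goldman bracket.

\item[(A2)] \emph{Filtration} \cite[Ch.~29]{Lu}. The Peter--Weyl filtration
of $O$ by the height $\langle\lambda,2\rho^\vee\rangle$ of highest weights
induces an algebra filtration $L_{\le j}$, $j\ge0$. Its terms are
$U$-submodules which are free direct summands of finite rank. At $v=1$,
over a field $k$, the graded pieces of $k[G]$ are sums of tensor products
$H^0(\lambda)\otimes H^0(\lambda^*)$ of dual Weyl modules, and the
associated graded algebra is finitely generated \cite{Gr}.

\item[(A3)] \emph{Quantum Frobenius} \cite{Lu90}, \cite[Ch.~35]{Lu},
\cite{DL}. Over $\Z[\xi]$ there is a central Hopf embedding
$\Fr:\Z[\xi][G]\to O$. It sends the matrix coefficients of a representation
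$V$ to those of the pullback $\Fr^*V$, whose weights are $p$ times those of
$V$. Modulo $1-\xi$ it is the map $f\mapsto f^p$ of $\Fp[G]$. The form
$\mathsf r$ equals $e\otimes e$ as soon as one argument lies in the image
of $\Fr$. By \eqref{E:product} we get a central embedding
$\Fr:\Z[\xi][G^m]\to L$. It sends invariants to invariants, and filtration
degree $\le j$ to filtration degree $\le pj$.

\item[(A4)] \emph{Boundary loops} \cite{AS,BFR}. The Wilson loop along
$\gamma_i$ colored by a module depends only on the character of the module.
This gives a ring homomorphism $c_i$ from $\Z[P]^W$ to $A_\Lambda$, whose
image is central in every $A_S$. Crossings and twists are trivial on
$\Fr^*V$, so at $v=\xi$ we have
\begin{equation}\label{E:adams}
c_i(\psi^p\chi)=\Fr(\chi\circ\gamma_i),\qquad\text{where }
(\psi^p\chi)(s)=\chi(s^p).
\end{equation}

\item[(A5)] \emph{Mapping classes} \cite{AS,BBJ}. A mapping class fixing
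each puncture acts on the algebras $A_S$, naturally in $S$, by formulas
built from the $R$-matrix and the ribbon element. The action fixes the
$c_i(\chi)$, is the usual one at $v=1$, and commutes with $\Fr$.
\end{enumerate}

\subsection{The sheaf $\cA_s$}
Let $\mathfrak m=(p,v-1)\subset\Lambda$. Since $\mathfrak m$ contains the
$p$-th cyclotomic polynomial, both $v=1$ and $v=\xi$ are specializations of
the local ring $\Lambda_{\mathfrak m}$.

\begin{prop}\label{P:finite}
The module $A_{\Lambda_{\mathfrak m}}$ is flat, and
$A_S=A_{\Lambda_{\mathfrak m}}\otimes S$ as filtered algebras for every
$\Lambda_{\mathfrak m}$-algebra $S$. If $S$ is an algebra over
$\Z_{(p)}[\xi]$ and $v=\xi$, then $A_S$ is a finite module over
$\Fr(Z\otimes S)$.
\end{prop}

Let $s\in T(\C)^n$ satisfy $s^p=t$. By \eqref{E:adams}, the quotient
\begin{equation}\label{E:slice}
A_\xi/\big(c_i(\chi)-\chi(s_i)\ :\ 1\le i\le n,\ \chi\text{ fundamental}\big)
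\end{equation}
is a finite module, through $\Fr$, over the ring of functions on the fiber
of $b$ at $t$. We define $\cA_s$ to be the resulting coherent sheaf of
algebras on $X_t$. It is defined over $\Q(\xi,s)$.

\begin{prop}\label{P:poisson}
The fibers of $\cA_s$ at two points of the same connected component of
$X_t(\C)$ are isomorphic algebras.
\end{prop}

\begin{prop}\label{P:mirror}
There is an isomorphism of $\C$-algebras $A_{\xi^{-1}}\to A_\xi^{\op}$
which commutes with $\Fr$ and with the maps $c_i$.
\end{prop}

\subsection{Proofs of propositions}

\begin{proof}[Proof of Proposition \ref{P:finite}]
The invariants in $L_{\le j}\otimes S$ are the vectors of weight zero
killed by the divided powers of the Chevalley generators. So they form the
kernel of a finite matrix $\Phi_j$ with entries in $\Lambda$. Over $\Q(v)$,
the dimension of this kernel is the multiplicity of the trivial character
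when the character of $L_{\le j}$ is expanded in Weyl characters. Over
$\Lambda/\mathfrak m=\Fp$, the module $L_{\le j}$ has a good filtration, by
(A2) and the theorem of Donkin and Mathieu on tensor products. So its
invariants have the same dimension \cite[II.4]{Ja}.

Thus $\Phi_j$ has the same rank at the closed point and at the generic
point of the local domain $\Lambda_{\mathfrak m}$. Over this ring it is
therefore equivalent to a diagonal matrix with entries $0$ and $1$. Its
kernel is free and commutes with every base change. This proves the first
assertion.

For the second it suffices to take $S=\Z_{(p)}[\xi]$. Form the Rees
algebras
$$\mathbf A=\bigoplus_j (A_S)_{\le j},\qquad
\mathbf Z=\bigoplus_j (Z\otimes S)_{\le j}.$$
By the first assertion, both reduce modulo $1-\xi$ to the algebra
$\mathbf R$ of invariants in the Rees algebra of $\Fp[G^m]$. That Rees
algebra is finitely generated by (A2), and so is $\mathbf R$, since $G$ is
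reductive. By (A3), $\Fr$ induces a homomorphism $\mathbf Z\to\mathbf A$
which multiplies degrees by $p$ and reduces to the $p$-th power map of
$\mathbf R$. Now $\mathbf R$ is finite over $\mathbf R^p$. Lift a finite
set of homogeneous module generators to $\mathbf A$. By Nakayama's lemma,
applied in each degree, the lifts generate $\mathbf A$ over $\mathbf Z$.
Hence their images generate $A_S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:poisson}]
We work over $\C[\ve]/(\ve^2)$ with $v=\xi+\ve$. We identify classical
functions with their images under $\Fr$, and a tilde denotes a lift from
$\ve=0$. By Proposition \ref{P:finite}, invariants have invariant lifts.
Choose these linearly. For $z\in Z\otimes\C$ the formula
$$[\wt z,\wt a]=\ve\,\partial_z(a)$$
defines a derivation $\partial_z$ of $A_\xi$. It kills the $c_i(\chi)$, so
it descends to the quotient \eqref{E:slice}. We claim that
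$\partial_z(z')$, for $z,z'\in Z\otimes\C$, is a fixed nonzero multiple of
the Goldman bracket of $z$ and $z'$.

Let $\omega$ be $\mathsf r$, or $\sigma$, or one of the factors of
$\sigma$. By (A3), $\omega-e\otimes e$ vanishes modulo $\ve$ when one of
its arguments is classical. So for classical $x,y$ we can write
$$(\omega-e\otimes e)(\wt x,\wt y)=\ve\,\omega'(x,y),$$
and $\omega'$ does not depend on the lifts. The coaction of $\wt x$ differs
from a termwise lift of the classical coaction by a multiple of $\ve$. This
difference is killed by $\omega-e\otimes e$ when the other argument is
classical modulo $\ve$. Therefore
\begin{equation}\label{E:first}
\omega(\wt x_{(1)},\wt y_{(1)})\,\wt x_{(0)}\otimes\wt y_{(0)}
=\wt x\otimes\wt y+\ve\,\omega'(x_{(1)},y_{(1)})\,x_{(0)}\otimes y_{(0)}.
\end{equation}
In particular $\omega\mapsto\omega'$ turns convolution products into sums.

The multiplicativity of $\mathsf r$ in each argument shows that
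$\mathsf r'$ is a derivation at $1\in G$ in each argument. So
$\mathsf r'\in\g\otimes\g$. Apply \eqref{E:first} to the relation
$$\mathsf r(x_{(1)},y_{(1)})\,x_{(2)}y_{(2)}
=y_{(1)}x_{(1)}\,\mathsf r(x_{(2)},y_{(2)})$$
of $O$. It shows that $[\wt x,\wt y]/\ve$ is given by the difference of the
left and right translates of $\mathsf r'$. A commutator is antisymmetric,
so the symmetric part of $\mathsf r'$ is $G$-invariant.

To see that this part is nonzero, let $\phi_\lambda$ be the diagonal matrix
coefficient of a highest weight vector of weight $\lambda\ne0$. Then
$\Fr(\phi_\lambda)=\phi_{p\lambda}$, and
$\mathsf r(\phi_{p\lambda},\phi_{p\lambda})=q^{\pm p^2(\lambda,\lambda)}$.
The derivative of this expression at $v=\xi$ is not zero, so
$\mathsf r'(\phi_\lambda,\phi_\lambda)\ne0$.

By \eqref{E:product} and \eqref{E:first}, the first order commutator of two
classical elements of $L$ is given by the same expression as at $v=1$, with
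$\mathsf r'$ in place of the derivative of $\mathsf r$ at $1$. The claim
now follows from (A1).

Let $Z_t$ be the ring of functions on the fiber of $b$ at $t$. We have
shown that the product of the algebra \eqref{E:slice} with $Z_t$ is a
Poisson $Z_t$-order: it is finite over the central subalgebra $Z_t$, and
the Hamiltonian derivations of $Z_t$ extend to it, linearly in the
Hamiltonian. By \cite[Theorem 4.2]{BG}, the fibers of a Poisson order are
isomorphic along a symplectic leaf. Each component of $X_t(\C)$ lies in one
leaf.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:mirror}]
At $v=\xi$ the algebra $L$ depends only on the ribbon category $\cat_\xi$
of finite dimensional modules \cite{BBJ}. Its product is the evaluation of
the diagram in which the first factor lies above the second. Composing the
product with the appropriate braiding gives the diagram in which the first
factor lies below the second. This is the product attached to the category
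$\cat_\xi^{\mathrm{rev}}$ with inverse braiding. On invariant elements the
braiding is the flip, so the algebra of invariants attached to
$\cat_\xi^{\mathrm{rev}}$ is $A_\xi^{\op}$. Under this identification the
boundary loops are unchanged, since they have no crossings. So are the
elements $\Fr(z)$, since crossings of Frobenius pullbacks are trivial.

The bar involution, together with the quasi-$R$-matrix as monoidal
structure, gives a ribbon equivalence
$\cat_{\xi^{-1}}\simeq\cat_\xi^{\mathrm{rev}}$ \cite[Ch.~4 and 32]{Lu}. It
preserves weights and divided powers, and the quasi-$R$-matrix acts
trivially on Frobenius pullbacks. So it preserves characters and commutes
with $\Fr^*$.
\end{proof}

\section{Lifting the Frobenius morphism}\label{S:frob}

\subsection{An integral model}
Extend $X^\circ$ to an open subscheme of $X$, with the same name. Choose a
nonempty open subscheme $S\subset T^n_{\Z[1/2]}$ with the following
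properties, where $f:\cX=X^\circ\times_BS\to S$ is the projection.
\begin{itemize}
\item The map $S\to B$ is \'etale, and $f$ is smooth of relative dimension
$2d$.
\item The bracket of (A1) is nondegenerate on every fiber of $f$.
\item The sheaves $R^if_*(\Z/2)$ are locally constant and commute with
every base change.
\end{itemize}
The first two conditions hold at the generic point of $T^n$, and so on an
open set. The third holds on an open set by Deligne's generic base change
theorem \cite[Th.~finitude, 1.9]{De}. By d\'evissage it then holds for all
the coefficient rings $\Z/2^a$.

Let $p$ be large enough that $S$ has points of characteristic $p$. Then $S$
contains the generic point of $T^n_{\Fp}$.

Since $t$ is very general, so is $s$. Thus $\Z[\xi][s^{\pm1}]$ is a Laurent
polynomial ring, and $\pi=1-\xi$ generates a prime ideal of it. Embed the
localization at this ideal in a complete discrete valuation ring $\oo$ with
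uniformizer $\pi$ and algebraically closed residue field $k$. Both $s$ and
$t$ define points of $S(\oo)$, because their reductions lie over the
generic point of $T^n_{\Fp}$. Let $\cX_t$ be the fiber of $\cX$ over
$t\in S(\oo)$. Let $Y_s$ and $Y_t$ be the fibers over the reductions of $s$
and $t$.

The scheme $X^\circ_k$ is defined over $\Fp$, and $t=s^p$. So $Y_t$ is the
Frobenius twist of $Y_s$, and the $k$-linear Frobenius endomorphism of
$X^\circ_k$ restricts to the relative Frobenius morphism $F:Y_s\to Y_t$.

By the third condition on $S$, the restriction maps
\begin{equation}\label{E:special}
H^*(Y_t,\Q_2)\longleftarrow H^*(\cX_t,\Q_2)\longrightarrow
H^*(\cX_t\otimes\overline{\oo[1/\pi]},\Q_2)
\end{equation}
are isomorphisms. The group on the right is $H^*(X_t(\C),\Q_2)$, by
invariance under extension of algebraically closed fields and the
comparison theorem.

Finally, forming the quotient \eqref{E:slice} with $A_\oo$ in place of
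$A_\xi$ defines a coherent sheaf of algebras $\cE$ on $\cX_t$. It is a
model of $\cA_s$.

\subsection{Reduction modulo $p$}

\begin{theo}\label{T:lift}
The sheaf $\cE$ is locally free of rank $p^{2d}$, and its restriction to
$Y_t$ is the sheaf of algebras $F_*\cO_{Y_s}$. The sheaf $\cA_s$ is an
Azumaya algebra of degree $p^d$.
\end{theo}

\begin{proof}
In $k$ we have $v=1$. By Proposition \ref{P:finite},
$A_\oo/\pi=Z\otimes k$. The elements $c_i(\chi)-\chi(s_i)$ reduce to the
equations of the fiber of $b$ over $s$. By (A3), the reduction of $\Fr$ is
the $k$-linear Frobenius. Hence $\cE|_{Y_t}=F_*\cO_{Y_s}$. This is locally
free of rank $p^{2d}$, because $Y_s$ is smooth.

The map $b$ is smooth along $Y_s$, so these equations form a regular
sequence there. Also $A_\oo$ has no $\pi$-torsion. Regard $A_\oo$ as a
finite module over the Noetherian central subring generated by the image of
$\Fr$ and the $c_i(\chi)$, and localize at a point of $Y_s$. Then $\pi$,
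followed by the $c_i(\chi)-\chi(s_i)$, is a regular sequence on this
module. Over a Noetherian local ring a regular sequence on a finite module
may be permuted. Therefore $\cE$ has no $\pi$-torsion along $Y_t$. By the
local criterion of flatness, $\cE$ is locally free of rank $p^{2d}$ in a
neighborhood of $Y_t$.Take a point of $Y_t(k)$, and lift it to $y\in\cX_t(\oo)$ by smoothness.
The fiber $E=y^*\cE$ is a free $\oo$-algebra, and
\begin{equation}\label{E:fiber}
E/\pi=k[u_1,\dots,u_{2d}]/(u_1^p,\dots,u_{2d}^p),
\end{equation}
where the $u_i$ are local coordinates on $Y_s$. Since $v-1=-\pi$, the
bracket $[\ ,\ ]/\pi$ on $E/\pi$ is induced, up to sign, by that of (A1).
The matrix $\{u_i,u_j\}$ is invertible, so each $\partial/\partial u_j$ is
a linear combination of Hamiltonian derivations with coefficients in
$E/\pi$. It follows that every nonzero Poisson ideal of $E/\pi$ contains a
unit, and that the Poisson center is $k$.

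Let $I$ be a nonzero two-sided ideal of $E[1/\pi]$. Then $I\cap E$ is
saturated in $E$, so it is stable under the operators $[a,\ ]/\pi$ for
$a\in E$. Its reduction is a nonzero Poisson ideal, hence all of $E/\pi$.
Thus $I=E[1/\pi]$. In the same way, the center of $E$ is saturated and
reduces into the Poisson center, so it has rank one. We conclude that
$E[1/\pi]$ is central simple of degree $p^d$.

By \eqref{E:special} in degree zero, the points $y$ meet every geometric
component of the generic fiber. So the open set where $\cA_s$ is Azumaya of
degree $p^d$ meets every component of $X_t(\C)$. By Proposition
\ref{P:poisson}, all fibers of $\cA_s$ are matrix algebras of size $p^d$. A
coherent sheaf of constant fiber dimension on a smooth variety is locally
free. This proves the remaining assertions.
\end{proof}

This establishes parts (1) and (2) of Theorem \ref{T:main}.

\subsection{Traces of mapping classes}
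Let $\vp$ be a mapping class fixing each puncture, for example a pure
braid, and let $\rho\in X_t(\C)$ be fixed by $\vp$. By (A5), $\vp$ acts on
the fiber of $\cA_s$ at $\rho$. It acts as conjugation by a matrix
$R_\vp$, which is unique up to a scalar. So the number
$$\Theta_p(\vp,\rho)=\tr(R_\vp)\,\tr(R_\vp^{-1})$$
is well defined. It is the trace of $\vp$ on the fiber.

\begin{theo}\label{T:trace}
Suppose that $\tau=\det(1-d_\rho\vp)$, computed on $T_\rho X_t$, is not
zero. Then for all sufficiently large primes $p$,
$$\Theta_p(\vp,\rho)^p\equiv\tau^{p-1}\pmod\pi.$$
In particular $\tr(R_\vp)\ne0$.
\end{theo}

\begin{proof}
The fixed point $\rho$ is isolated, so it is defined over a finite
extension of $\Q(t)$. For large $p$ this extension is unramified over the
generic point of $T^n_{\Fp}$. So its compositum with $\Q(\xi,s)$ embeds in
$\oo[1/\pi]$, and the congruence is taken there. Again for large $p$, the
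point $\rho$ extends to a fixed point $y\in\cX_t(\oo)$, and $\tau$ is a
unit.

Thus $\Theta_p$ lies in $\oo$ and reduces to the trace of $\vp$ on the
algebra \eqref{E:fiber}. Filter this algebra by the powers of its maximal
ideal. If $\mu_1,\dots,\mu_{2d}$ are the eigenvalues of $\vp$ on the
cotangent space of $Y_s$, the trace is
$$\prod_i(1+\mu_i+\dots+\mu_i^{p-1})=\prod_i(1-\mu_i)^{p-1}.$$
The eigenvalues at the corresponding point of $Y_t$ are the $\mu_i^p$. So
$\tau$ reduces to $\prod_i(1-\mu_i)^p$, which gives the congruence.
\end{proof}

\section{Characteristic classes and the Verlinde formula}\label{S:chern}

\subsection{The class $\kappa$}
Let $\cA$ be an Azumaya algebra of degree $a$, written locally as
$\End(V)$. The bundle $V^{\otimes a}\otimes(\det V)^{-1}$ is associated to
a representation of $PGL_a$, so it is a globally defined algebraic vector
bundle. We define $\kappa(\cA)$ as the $a$-th root of its Chern character
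with constant term $a$. This agrees with the formula of the introduction.
The components of $\kappa(\cA)$ are rational combinations of classes of
algebraic cycles, and
\begin{equation}\label{E:square}
\kappa(\cA)\,\kappa(\cA^{\op})=\ch(\cA).
\end{equation}

\begin{lem}\label{L:ch}
For large $p$,
$$\ch(\cA_s)=\prod_{i=1}^d
\left(\frac{\sinh(x_i/2)}{\sinh(x_i/2p)}\right)^2.$$
\end{lem}

\begin{proof}
The bundles $\cA_s$ and $TX_t$ both extend to $\cX_t$. By
\eqref{E:special} and Theorem \ref{T:lift}, it is enough to prove the
formula for $F_*\cO_{Y_s}$ in the cohomology of $Y_t$.

The bundle $F^*F_*\cO$ is the structure sheaf of $Y_s\times_{Y_t}Y_s$.
Filter it by the powers of the ideal of the diagonal. The associated graded
bundle is the symmetric algebra of $\Omega_{Y_s}$ modulo the ideal
generated by the $p$-th powers of sections of $\Omega_{Y_s}$ \cite{PR}. Let
$w_1,\dots,w_{2d}$ be the Chern roots of $\Omega_{Y_s}$. By the splitting
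principle,
$$F^*\ch(F_*\cO)=\prod_{j=1}^{2d}\frac{e^{pw_j}-1}{e^{w_j}-1}.$$
Now $F^*\Omega_{Y_t}$ is the pullback of $\Omega_{Y_s}$ by the absolute
Frobenius, so its Chern roots are the $pw_j$. Also $F^*$ is an isomorphism
on \'etale cohomology. Therefore
$$\ch(F_*\cO)=\prod_x\frac{e^{x}-1}{e^{x/p}-1},$$
where $x$ runs over the Chern roots of $\Omega_{Y_t}$. Grouping the roots
in pairs $\pm x_i$ gives the result.
\end{proof}

\begin{lem}\label{L:galois}
For large $p$, $\kappa(\cA_s)=\kappa(\cA_s^{\op})$.
\end{lem}

\begin{proof}
Let $K=\Q(t)$, and let $\overline K$ be its algebraic closure in $\C$.
Consider the span of the classes of algebraic cycles in
$\bigoplus_iH^{2i}(X_t\otimes\overline K,\Q_2(i))$. It is finite
dimensional, so it is spanned by finitely many cycles. These are defined
over a finite extension $K_1$ of $K$, which does not depend on $p$. Thus
$\operatorname{Gal}(\overline K/K_1)$ fixes the class $\kappa$ of every
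Azumaya algebra on $X_t\otimes\overline K$.

Take $p>[K_1:K]$, unramified in the algebraic closure of $\Q$ in $K_1$.
Then $[K_1(\xi):K_1]=p-1$. Since $[K(s):K]$ is a power of $p$ and
$[K_1:K]$ is prime to $p$, the degree $[K_1(s):K_1]$ is a power of $p$. So
$K_1(\xi)$ and $K_1(s)$ are linearly disjoint over $K_1$. Hence some
element of $\operatorname{Gal}(\overline K/K_1)$ fixes $s$ and sends $\xi$
to $\xi^{-1}$. It carries $\cA_s$ to the sheaf defined by $\xi^{-1}$ and
$s$. By Proposition \ref{P:mirror}, that sheaf is isomorphic to
$\cA_s^{\op}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:main}]
By \eqref{E:square} and Lemma \ref{L:galois}, $\kappa(\cA_s)$ is the square
root of $\ch(\cA_s)$ with constant term $p^d$. Part (3) follows from Lemma
\ref{L:ch}. The conditions imposed on $p$ involve only $D$, the scheme $S$
and the field $K_1$. All very general $t$ give the same variety over the
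same rational function field. So these conditions depend only on $G$ and
$\Sigma$.
\end{proof}

\subsection{The Verlinde formula at fractional level}
Let $G=SL_N$, and let $t$ be very general and unitary. Let $M$ be the
moduli space of flat $SU(N)$-connections with monodromies conjugate to the
$t_i$, and suppose that it is not empty. All these connections are
irreducible. So $M$ is a compact symplectic manifold of real dimension
$2d$, contained in $X_t(\C)$, and $TX_t|_M=TM\otimes_{\mathbb R}\C$.

A complex structure on $\Sigma$ identifies $M$ with a moduli space of
stable parabolic bundles. Let $k\ge1$, and let $\lambda_1,\dots,\lambda_n$
be weights of level $k$ whose sum lies in the root lattice. Suppose that
$(\lambda_i/k)$ lies in the same chamber of parabolic weights as $t$. Then
$M$ carries a theta line bundle $\mathcal L_{k,\lambda}$. Its Euler
characteristic is the Verlinde number $V_k(\Sigma;\lambda)$, the dimension
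of the space of conformal blocks \cite{Pa,Te}.

\begin{cor}\label{C:verlinde}
For $p>p_0$, Equation \eqref{E:level} holds. In particular,
$$\int_M\exp\left(\frac{c_1(\mathcal L_{k,\lambda})+\frac12c_1(M)}{p}\right)
\kappa(\cA_s)\,\widehat A(M)=V_k(\Sigma;\lambda).$$
\end{cor}

\begin{proof}
On $M$ we may take the $x_i$ to be the Chern roots of the complex tangent
bundle. Theorem \ref{T:main} gives
$$\kappa(\cA_s)\,\widehat A(M)=\prod_{i=1}^d\frac{x_i/2}{\sinh(x_i/2p)}
=p^d\prod_{i=1}^d\frac{x_i/2p}{\sinh(x_i/2p)}.$$
So the component of degree $2j$ of $e^\eta\kappa(\cA_s)\widehat A(M)$ is
$p^{d-j}$ times that of $e^{p\eta}\widehat A(M)$. The case $j=d$ is
\eqref{E:level}. The second formula follows from the Riemann--Roch theorem,
since the Todd class of $M$ is $e^{c_1(M)/2}\widehat A(M)$.
\end{proof}

The next corollary holds for every $G$.

\begin{cor}
Suppose that $p>p_0$ and that $\ch_2(TX_t)\ne0$ in $H^4(X_t,\Q)$. Then the
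holonomy bundle is topologically nontrivial and admits no projectively flat
connection, and the vector bundle $\cA_s$ is not stably free.
\end{cor}

\begin{proof}
The component of $\kappa(\cA_s)$ of degree $4$ is
$p^{d-2}(p^2-1)\ch_2(TX_t)/24$. It would vanish for a projectively flat
bundle. The class $\ch_2(\cA_s)$ is $2p^d$ times this component.
\end{proof}

For example, take $G=SL_2$ and a sphere with five punctures, and let all
the $t_i$ have trace close to $0$. Then $M$ is a del Pezzo surface of
degree $4$ \cite{Ca}, whose first Pontryagin number is $-12$. We get
$\int_M\kappa(\cA_s)=-(p^2-1)/2$. So the holonomy bundle is already
nontrivial for braids on four strands.

\section{Example: the semi-cyclic modules}\label{S:example}

In this section we use the notation of \cite[\S6]{GP}. Thus $\xi$ is any of
the roots of unity allowed there, $r$ is the order of $\xi^2$, and
$\{x\}=\xi^x-\xi^{-x}$. The connections take values in the Borel subgroup
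of $SL_2(\C)$.

\subsection{The holonomy braiding}
A semi-cyclic module is realized as $V_\alpha^t=\exp(-t\f)V_\alpha$. Here
$V_\alpha$ is a nilpotent module graded by the eigenvalues of $H$, the
number $t$ is complex, and $\f=F^{[r]}$ is a divided power. We identify
$V_\alpha^t$ with $V_\alpha$ by means of $\exp(-t\f)$. By
\cite[\S6.4]{GP}, the holonomy braiding is the flip composed with
\begin{equation}\label{E:R}
R(t_1)=\xi^{H\otimes H/2}\sum_{j=0}^{r-1}
\frac{\{1\}^{2j}}{\{j\}!}\,\xi^{j(j-1)/2}\,\Ad_{t_1}(E)^j\otimes F^j,
\end{equation}
where $\Ad_t(E)=\exp(t\f)E\exp(-t\f)$. At a crossing the parameters
$(t_1,t_2)$ change by an invertible linear map, whose coefficients depend
only on the weights $\alpha$. By \cite[\S6.5]{GP}, the Markov trace of an
endomorphism $u$ of $V_\alpha^t\otimes W$ is
\begin{equation}\label{E:markov}
\frac{\{\alpha\}}{\{r\alpha\}}\,
\tr_\C\big((\mathrm{Id}\otimes K^{1-r})\,u\big).
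\end{equation}
When all the parameters $t$ vanish, these formulas define the nilpotent
invariant $\mathsf N(L;\alpha)$ of \cite{ADO,GPT}, normalized by
\eqref{E:markov}.

\subsection{The conjecture of Geer and Patureau-Mirand}
The following statement was conjectured in \cite[\S6.7]{GP}.

\begin{theo}\label{T:semi}
For every admissible $G$-link $(L,\rho)$ in the sense of \cite{GP}, the
semi-cyclic invariant satisfies $F'(L,\rho)=\mathsf N(L;\alpha)$, where
$\alpha$ lists the weights of the modules which color the components.
\end{theo}

\begin{proof}
The element $[E,\f]=F^{[r-1]}\{H+1-r\}$ commutes with $\f$, because $F$ and
$K$ do. Hence $\Ad_t(E)=E-t[E,\f]$. The operator $E$ has weight $2$, and
$[E,\f]$ has weight $2-2r$.

Give each variable $t$ the weight $2r$. Then $\Ad_t(E)$ is homogeneous of
weight $2$, and \eqref{E:R} is a polynomial in $t_1$ which is homogeneous
of weight $0$. The sum in \eqref{E:R} is the identity plus a nilpotent
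operator, so the same is true of $R(t_1)^{-1}$.

Present $(L,\rho)$ as the closure of a colored braid. The parameters at
each crossing are linear forms in the parameters $t_1,\dots,t_n$ at the
bottom. So the operator of the braid is the value at $(t_1,\dots,t_n)$ of a
matrix polynomial which is homogeneous of weight $0$. Its part of degree
$j$ in the $t_i$ lowers the total eigenvalue of $H$ by $2rj$. For $j>0$
this part has no diagonal entries in a basis of weight vectors.

Since $K$ is diagonal in such a basis, only the part of degree $0$
contributes to \eqref{E:markov}. This part is the operator of the braid on
the nilpotent modules $V_\alpha$.
\end{proof}

\end{document}
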